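\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{On the Erd\H{o}s--Hajnal exponent of graphs of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\eta_d$ be the largest real number such that every $n$-vertex graph of VC-dimension at most $d$ has a clique or an independent set of size at least $n^{\eta_d}$. Nguyen, Scott and Seymour proved that $\eta_d>0$, and the best known bounds were $d^{-O(d)}\leq \eta_d\leq O(1/d)$. We show that $\eta_d=(1+o(1))/(2d)$. We also find the asymptotically optimal exponent in R\"odl's theorem for these graphs, and prove that tournaments of VC-dimension at most $d$ have transitive subtournaments of size $n^{(1-o(1))/d}$.
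\end{abstract}

\section{Introduction}

A \emph{homogeneous set} in a graph is a clique or an independent set. A typical $n$-vertex graph has homogeneous sets of only logarithmic size. Erd\H{o}s and Hajnal \cite{EH} conjectured that forbidding any fixed induced subgraph raises this to a power of $n$. They proved the bound $2^{\Omega(\sqrt{\log n})}$, which Buci\'c, Nguyen, Scott and Seymour \cite{BNSS} improved to $2^{\Omega(\sqrt{\log n\log\log n})}$. Polynomial bounds have been established in a number of special cases, recently for every forbidden induced path \cite{Nguyen,HZZ}.

One of the broadest of these cases is that of bounded VC-dimension. A set $S$ of vertices in a graph is \emph{shattered} if every subset of $S$ has the form $N(x)\cap S$ for some vertex $x$. The \emph{VC-dimension} of the graph is the largest size of a shattered set. For tournaments, the definition is the same with out-neighbourhoods. Semi-algebraic graphs and stable graphs have bounded VC-dimension, and polynomial bounds for them are due to Alon, Pach, Pinchasi, Radoi\v{c}i\'c and Sharir \cite{APPRS} and to Malliaris and Shelah \cite{MS}, respectively. For general graphs of bounded VC-dimension, Fox, Pach and Suk \cite{FPS} found homogeneous sets of size $2^{(\log n)^{1-o(1)}}$, and Nguyen, Scott and Seymour \cite{NSS} then obtained a polynomial bound.

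This leaves the problem of determining the exponent. Let $\eta_d$ be the largest real number such that, for every $n$, every $n$-vertex graph of VC-dimension at most $d$ has a homogeneous set of size at least $n^{\eta_d}$. The argument of \cite{NSS} gives a lower bound on $\eta_d$ which is doubly exponentially small in $d$. Sun, Wang and Zeng \cite{SWZ} recently improved this to $\eta_d\geq d^{-O(d)}$. In the other direction, a probabilistic construction in \cite{FPS} gives $\eta_d=O(1/d)$. Our first result closes this exponential gap. Together with Claim \ref{claim:sharp} below, it shows that
$$
\eta_d=\frac{1+o(1)}{2d}\qquad\text{as } d\to\infty .
$$

\begin{theorem}\label{thm:EH}
For every $0<\gamma<1$ there is $d_0$ such that the following holds for all $d\geq d_0$ and all $n\geq 1$.
\begin{enumerate}
\item Every $n$-vertex graph of VC-dimension at most $d$ has an induced cograph on at least $n^{(1-\gamma)/d}$ vertices, and hence a homogeneous set of size at least $n^{(1-\gamma)/(2d)}$.
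\item Every $n$-vertex tournament of VC-dimension at most $d$ has a transitive subtournament on at least $n^{(1-\gamma)/d}$ vertices.
\end{enumerate}
Moreover, both statements hold for every $d\geq 1$ if $1-\gamma$ is replaced with a suitable absolute constant $c>0$.
\end{theorem}

The proof does not use the results of \cite{NSS,SWZ}, so it also gives a new and short proof that $\eta_d>0$.

Our second result is about large sets which are nearly homogeneous. R\"odl \cite{Rodl} proved that a graph with a forbidden induced subgraph has a set of linear size whose density is at most $\varepsilon$ or at least $1-\varepsilon$. For graphs of bounded VC-dimension, it was shown in \cite{NSS} that this set can be taken to have size $\varepsilon^{\beta}n$ for some $\beta=\beta(d)$. The following theorem shows that $\beta=(2+o(1))d$ suffices.

\begin{theorem}\label{thm:Rodl}
Let $d\geq 1$ and $\beta>1/\eta_d$, and let $\varepsilon>0$ be sufficiently small in terms of $d$ and $\beta$. Then every $n$-vertex graph $G$ of VC-dimension at most $d$ has a set $U$ of at least $\varepsilon^{\beta}n$ vertices such that $G[U]$ or its complement has at most $\varepsilon\binom{|U|}{2}$ edges.
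\end{theorem}

The constants in both graph statements are best possible. To see this, we take the lexicographic product of a sparse random graph with its complement. Sparse random graphs were already used for this purpose in \cite{FPS}.

\begin{claim}\label{claim:sharp}
For every $d\geq 7$ there are graphs of VC-dimension at most $d$, with an arbitrarily large number $n$ of vertices, in which all homogeneous sets have size $O_d(n^{1/(2d-6)}\log n)$. In particular, $\eta_d\leq 1/(2d-6)$.
\end{claim}

\begin{proof}
Put $r=d-3$, $h=r+4$ and $q=\binom{h}{3}-2h$. As $r\geq 4$, we have $q>rh$. Let $R\sim G(m,p)$, where $p=m^{-1/r}$ and $m\to\infty$. By the first moment method, with high probability $\omega(R)\leq 2r+1$ and $\alpha(R)=O(m^{1/r}\log m)$. With high probability we also have the following:
\begin{itemize}
\item[$(*)$] For every set $T$ of $h$ vertices, fewer than $q$ of the $(h-3)$-subsets of $T$ have the form $N_R(x)\cap T$ with $x\notin T$.
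\end{itemize}
Indeed, the expected number of sets $T$ violating $(*)$ is $O_d(m^{h+q}p^{(h-3)q})=O_d(m^{h-q/r})=o(1)$. Fix a graph $R$ with these properties.

Obtain $G$ by replacing each vertex $a$ of $R$ with a set $V_a$ inducing a copy of the complement of $R$. The pair $(V_a,V_b)$ is complete if $ab\in E(R)$, and empty otherwise. Then $G$ has $n=m^2$ vertices, and $\alpha(G)=\omega(G)=\alpha(R)\omega(R)=O_d(n^{1/(2r)}\log n)$.

Suppose that a set $S$ of size $h=d+1$ is shattered in $G$. A vertex which distinguishes two vertices of $V_a$ must lie in $V_a$, and all vertices of $V_a$ have the same neighbours outside $V_a$. Hence $S$ either lies inside a single set $V_a$, or meets each $V_a$ at most once.

In the first case, every $3$-subset of $S$ is the trace on $S$ of the neighbourhood of a vertex of $V_a$, and at most $h$ of these vertices belong to $S$. Passing to complements contradicts $(*)$. In the second case, let $T=\{a: V_a\cap S\neq\emptyset\}$. The vertices of $\bigcup_{a\in T}V_a$ have at most $2h$ distinct traces on $S$. Thus at least $q$ of the $(h-3)$-subsets of $S$ are traces of vertices outside this union, which again contradicts $(*)$.
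\end{proof}

If the conclusion of Theorem \ref{thm:Rodl} holds for some $\beta$, then taking $\varepsilon=n^{-1/(\beta+1)}$ and applying Tur\'an's theorem gives a homogeneous set of size $\Omega(n^{1/(\beta+1)})$. So Claim \ref{claim:sharp} forces $\beta\geq 2d-7$ when $d\geq 7$.

The rest of this section fixes notation and describes the method. Section \ref{sect:lemmas} contains the main lemmas, from which Theorems \ref{thm:EH} and \ref{thm:Rodl} are deduced in Sections \ref{sect:EH} and \ref{sect:Rodl}.

\subsection{Notation and preliminaries}

We write $\log$ for the logarithm to base $2$ and $\ln$ for the natural logarithm. Graphs and tournaments are treated together, with $N(x)$ standing for the neighbourhood or the out-neighbourhood of $x$. For vertices $x,x'$ and a vertex set $F$, put
$$
\Delta(x,x')=N(x)\,\triangle\,N(x')
\qquad\text{and}\qquad
M(F)=F\cup\bigcup_{x,x'\in F}\Delta(x,x').
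$$
So a vertex outside $M(F)$ lies outside $F$, and belongs either to all or to none of the sets $N(x)$, $x\in F$.

A pair $(X,Y)$ of disjoint vertex sets is \emph{homogeneous} if $Y\subseteq N(x)$ for all $x\in X$, or $Y\cap N(x)=\emptyset$ for all $x\in X$. A set is \emph{decomposable} if it is a singleton, or it is the union of two decomposable sets which form a homogeneous pair. In a graph, the decomposable sets are those inducing \emph{cographs}. Cographs are perfect, so a decomposable set $F$ contains a homogeneous set of size at least $\sqrt{|F|}$. In a tournament, the decomposable sets are those inducing transitive subtournaments.

Shattering and VC-dimension are defined for arbitrary set systems in the same way as for the system of neighbourhoods. By the Sauer--Shelah lemma \cite{Sauer,Shelah}, a set system of VC-dimension at most $d$ has at most $(em/d)^d$ traces on any set of size $m\geq d$. We need the $\varepsilon$-net theorem of Haussler and Welzl in the following form, for which see also \cite[Section 10.2]{Matousek}.

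\begin{theorem}[\cite{HW,BEHW}]\label{thm:net}
Let $D\geq 2$ and $0<\theta\leq 1/2$, and let $\mathcal{F}$ be a set system of VC-dimension at most $D$ on a finite nonempty set $Y$. Then there is $S\subseteq Y$ of size $O(D\theta^{-1}\log(1/\theta))$ which intersects every member of $\mathcal{F}$ of size at least $\theta|Y|$. The implied constant is absolute.
\end{theorem}

\subsection{Outline of the proofs}

Our starting point is the method by which Gishboliner and Tomon \cite{GT} found polynomial homogeneous sets in $3$-graphs with no four vertices spanning exactly two edges. They repeatedly split a set into a nearly homogeneous pair and a leftover set, discard the leftovers, and record the splits in a cograph. (Cographs also serve as the target in \cite{EH,FPS}.) They single out the main obstacle to this plan: a nearly homogeneous pair may stop being so once its sides have been cut into much smaller pieces. In their setting one can make the error tiny from the outset, because their splitting lemma controls the error independently of the sizes of the parts.

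For graphs of VC-dimension $d$, reducing the error to $\theta$ may shrink a part by a factor of about $\theta^{d}$, so we cannot afford this. Instead, we tighten the error of every split gradually. The decomposition runs for $L$ rounds, and each round multiplies the number of pieces by $k$. Consider a split made inside a set $Y$. After $j$ more rounds, we require that any two vertices of the same piece agree on all but roughly a $k^{-j}$-fraction of $Y$. This is enforced by testing adjacency to a net in $Y$ of size roughly $dk^j$. These errors are small enough that most vertices of $Y$ see the whole cograph eventually built on one side of the split in the same way.

The difficulty is that each round now involves tests on behalf of all earlier rounds. Applying the Sauer--Shelah lemma to each round separately only shows that there are at most about $k^{dL^2}$ classes. The main new point is that the true bound is about $k^{dL}$. Each test is \emph{chosen} in one round and \emph{performed} in a later one; in between, call it pending. In Lemma \ref{lem:delay}, we encode every class by a set of tests of which at most $d$ are pending at any given time. A test which is pending for $j$ rounds is one of roughly $dk^j$ candidates, so the number of such sets grows by a factor of only about $k^d$ per round. Thus roughly $k^{dL}$ vertices suffice for a cograph of size $k^L$, which gives Theorem \ref{thm:EH}.

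Theorem \ref{thm:Rodl} follows by counting homogeneous sets in a random sample, in the manner of Buci\'c, Fox and Pham \cite{BFP}.

\section{The Main Lemmas}\label{sect:lemmas}

Throughout this section, $d\geq 1$ and $G$ is a graph or a tournament of VC-dimension at most $d$ with vertex set $V$. The first lemma is the standard way of using nets to group vertices with similar neighbourhoods.

\begin{lemma}\label{lem:net}
There is an absolute constant $C_0\geq 1$ with the following property. For every nonempty $Y\subseteq V$ and $0<\theta\leq 1/2$, there is $S\subseteq Y$ with $|S|\leq C_0d\theta^{-1}\log(1/\theta)$ such that any $x,x'\in V$ with $N(x)\cap S=N(x')\cap S$ satisfy $|\Delta(x,x')\cap Y|\leq\theta|Y|$.
\end{lemma}

\begin{proof}
On a set of size $10d$, the neighbourhoods have at most $(10e)^d$ traces, so the sets $\Delta(x,x')$ have at most $(10e)^{2d}<2^{10d}$ traces. Hence the system $\{\Delta(x,x')\cap Y: x,x'\in V\}$ has VC-dimension less than $10d$. Let $S$ be given by Theorem \ref{thm:net} for this system. If $N(x)\cap S=N(x')\cap S$, then $S$ misses $\Delta(x,x')\cap Y$, so this set has size less than $\theta|Y|$.
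\end{proof}

A set of binary vectors \emph{shatters} a set $Z$ of coordinates if its projection to $Z$ is all of $\{0,1\}^Z$. In particular, it shatters the empty set exactly when it is nonempty. The next lemma comes from the theory of order shattering of Anstee, R\'onyai and Sali \cite{ARS}. We give the short proof of the form we need.

\begin{lemma}\label{lem:order}
For every $\mathcal{F}\subseteq\{0,1\}^m$ there is a family $\mathcal{Z}$ of subsets of $[m]$ with $|\mathcal{Z}|=|\mathcal{F}|$ and the following property. For every $Z\in\mathcal{Z}$ and $0\leq p\leq m$, there is $\sigma\in\{0,1\}^p$ such that the members of $\mathcal{F}$ beginning with $\sigma$ shatter $Z\setminus[p]$.
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=0$, take $\mathcal{Z}=\emptyset$ if $\mathcal{F}$ is empty and $\mathcal{Z}=\{\emptyset\}$ otherwise. Let $m\geq 1$. For $i=1,2$, let $\mathcal{F}_i$ be the set of vectors in $\{0,1\}^{m-1}$ which have at least $i$ extensions in $\mathcal{F}$, and let $\mathcal{Z}_i$ be the family given for $\mathcal{F}_i$ by the induction hypothesis. Put
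$$
\mathcal{Z}=\mathcal{Z}_1\cup\{Z\cup\{m\}: Z\in\mathcal{Z}_2\}.
$$
Then $|\mathcal{Z}|=|\mathcal{F}_1|+|\mathcal{F}_2|=|\mathcal{F}|$. If $p=m$, any $\sigma\in\mathcal{F}$ works. If $p<m$, we use the vector $\sigma$ supplied by the induction hypothesis. For $Z\in\mathcal{Z}_1$ it works because every member of $\mathcal{F}_1$ extends to a member of $\mathcal{F}$. For $Z\cup\{m\}$ with $Z\in\mathcal{Z}_2$ it works because both extensions of every member of $\mathcal{F}_2$ lie in $\mathcal{F}$.
\end{proof}

We now prove a version of the Sauer--Shelah lemma for adaptive tests whose answers arrive with a delay. In the statement, test $i$ is chosen at time $a(i)$ and performed at time $b(i)$. The vertex it uses may depend on all the answers available when it is chosen.

\begin{lemma}\label{lem:delay}
Let $L\geq 1$ be an integer, let $I$ be a finite set, and for each $i\in I$ let $0\leq a(i)<b(i)\leq L$ be integers. Let $W\subseteq V$, and for each $i\in I$ let $y_i:W\to V$ be a function. For $x\in W$, define $f(x)\in\{0,1\}^I$ by setting $f_i(x)=1$ if and only if $y_i(x)\in N(x)$. Suppose that for every $i\in I$, the vertex $y_i(x)$ is determined by the values $f_j(x)$ with $b(j)\leq a(i)$. Then for every $0<\lambda\leq 1$,
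$$
|f(W)|\leq\lambda^{-dL}\prod_{i\in I}\left(1+\lambda^{b(i)-a(i)}\right).
$$
\end{lemma}

\begin{proof}
Identify $I$ with $[m]$ so that $b$ is nondecreasing, and let $\mathcal{Z}$ be the family given by Lemma \ref{lem:order} for $\mathcal{F}=f(W)$. Fix $Z\in\mathcal{Z}$. For an integer $0\leq t<L$, put
$$
Z_t=\{i\in Z: a(i)\leq t<b(i)\}.
$$
We claim that $|Z_t|\leq d$. Let $p$ be such that $\{j: b(j)\leq t\}=[p]$, and note that $Z_t\subseteq Z\setminus[p]$. By Lemma \ref{lem:order}, there is a nonempty set $W'\subseteq W$ such that $f_1,\dots,f_p$ are constant on $W'$ and $f(W')$ shatters $Z_t$. Each $i\in Z_t$ has $a(i)\leq t$, so $y_i$ is constant on $W'$, say with value $v_i$. As $f(W')$ shatters $Z_t$, the vertices $v_i$, $i\in Z_t$, are distinct and form a shattered set in $G$. This proves the claim.

Summing over $t$ gives
$$
w(Z):=\sum_{i\in Z}\big(b(i)-a(i)\big)=\sum_{t=0}^{L-1}|Z_t|\leq dL .
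$$
Therefore
$$
\lambda^{dL}|f(W)|=\lambda^{dL}|\mathcal{Z}|\leq\sum_{Z\subseteq I}\lambda^{w(Z)}=\prod_{i\in I}\left(1+\lambda^{b(i)-a(i)}\right). \qedhere
$$
\end{proof}

\noindent
The next lemma is the core of the paper.

\begin{lemma}\label{lem:main}
There is an absolute constant $C\geq 1$ such that the following holds for all integers $k\geq 2$ and $L\geq 1$. If
$$
|V|\geq\left(9^k\,(Ck\log k)^d\right)^L,
$$
then $G$ has a decomposable set of size $k^L$.
\end{lemma}

We first describe the plan. A piece reached after $t$ rounds is called good if it contains a decomposable set of size $k^{L-t}$ which most vertices of the earlier sets see in a uniform way. If the whole vertex set is good, we are done. We show that a bad piece can be partitioned into bad pieces of the next round, after discarding a leftover set of controlled size. Bad pieces of the last round are small, and by Lemma \ref{lem:delay} there are few of them. This bounds $|V|$.

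\begin{proof}[Proof of Lemma \ref{lem:main}]
Set
$$
C:=4e^{24C_0},\qquad
\theta_j:=\tfrac13(2k)^{-j}\quad(j\geq 0),\qquad
m_j:=\left\lfloor 12C_0\,d\,j\,(2k)^j\log k\right\rfloor\quad(j\geq 1).
$$
For $j\geq 1$ we have $\log(1/\theta_j)\leq 4j\log k$. So by Lemma \ref{lem:net}, for every nonempty $Y\subseteq V$ and $j\geq 1$ we can fix a list $S(Y,j)$ of exactly $m_j$ vertices of $Y$, with repetitions allowed, such that
\begin{equation}\label{eq:net}
|\Delta(x,x')\cap Y|\leq\theta_j|Y|
\quad\text{whenever $N(x)$ and $N(x')$ agree on $S(Y,j)$.}
\end{equation}

For $0\leq t\leq L$, a \emph{chain of length $t$} is a sequence of nonempty sets
$$
V=X_0\supseteq Y_0\supseteq X_1\supseteq Y_1\supseteq\dots\supseteq Y_{t-1}\supseteq X_t,
$$
defined recursively as follows. The only chain of length $0$ consists of $X_0=V$. Given a chain of length $t<L$, choose any nonempty $Y_t\subseteq X_t$. Partition $Y_t$ into classes, putting $x$ and $x'$ in the same class if and only if $N(x)$ and $N(x')$ agree on all of the lists
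$$
S(Y_s,t+1-s),\qquad 0\leq s\leq t.
$$
Taking $X_{t+1}$ to be any one of these classes gives a chain of length $t+1$, which we call an \emph{extension through $Y_t$} of the given chain. By \eqref{eq:net}, every chain of length $t$ satisfies
\begin{equation}\label{eq:chain}
|\Delta(x,x')\cap Y_s|\leq\theta_{t-s}|Y_s|\qquad\text{for all } x,x'\in X_t \text{ and } 0\leq s<t.
\end{equation}

A chain of length $t$ is \emph{good} if there is a decomposable set $F\subseteq X_t$ of size $k^{L-t}$ such that
\begin{equation}\label{eq:good}
|M(F)\cap Y_s|\leq\theta_{t-s-1}|Y_s|\qquad\text{for all } 0\leq s<t.
\end{equation}
We then call $F$ a \emph{witness} for the chain. A chain with no witness is \emph{bad}. Our goal is to prove that the chain of length $0$ is good.

\begin{claim}\label{claim:split}
For every bad chain of length $t<L$, there is $Y\subseteq X_t$ with $|Y|\geq 3^{-k}|X_t|$ such that all extensions of the chain through $Y$ are bad.
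\end{claim}

\begin{proof}
Suppose that there is no such $Y$. Starting with $U_1=X_t$, we construct sets $U_1\supseteq U_2\supseteq\dots\supseteq U_{k+1}$ with $|U_i|\geq 3^{1-i}|X_t|$, together with sets $F_i\subseteq U_i$ for $i\in[k]$.

Suppose that $i\leq k$ and that $U_i$ has been defined. By assumption, some extension through $U_i$ is good; let $F_i\subseteq U_i$ be a witness for it. Then $F_i$ is decomposable and has size $k^{L-t-1}$. Condition \eqref{eq:good} for this extension, which has length $t+1$, says that
\begin{equation}\label{eq:witness}
|M(F_i)\cap U_i|\leq\tfrac13|U_i|
\qquad\text{and}\qquad
|M(F_i)\cap Y_s|\leq\theta_{t-s}|Y_s|\quad\text{for all } 0\leq s<t.
\end{equation}
Each vertex of $U_i\setminus M(F_i)$ belongs to all or to none of the sets $N(x)$, $x\in F_i$. Let $U_{i+1}$ consist of the vertices of the more frequent kind. Then $|U_{i+1}|\geq|U_i|/3$, the sets $F_i$ and $U_{i+1}$ are disjoint, and $(F_i,U_{i+1})$ is homogeneous. This completes the construction.

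Let $F=F_1\cup\dots\cup F_k$. The sets $F_i$ are pairwise disjoint, so $|F|=k^{L-t}$. For every $i<k$ the pair $(F_i,F_{i+1}\cup\dots\cup F_k)$ is homogeneous, so $F$ is decomposable. Now pick $x_i\in F_i$ for each $i$, and observe that
$$
M(F)\subseteq\bigcup_{i=1}^kM(F_i)\;\cup\;\bigcup_{i=2}^k\Delta(x_1,x_i).
$$
Since $x_1,\dots,x_k\in X_t$, we get from \eqref{eq:chain} and \eqref{eq:witness} that for every $0\leq s<t$,
$$
|M(F)\cap Y_s|\leq(2k-1)\theta_{t-s}|Y_s|\leq\theta_{t-s-1}|Y_s|.
$$
Thus $F$ is a witness for the given chain, which is a contradiction.
\end{proof}

\begin{claim}\label{claim:small}
Every bad chain of length $L$ satisfies $|X_L|<(2k)^L$.
\end{claim}

\begin{proof}
Let $x\in X_L$. The set $F=\{x\}$ is not a witness, and $|M(F)|=1$. Hence $\theta_{L-s-1}|Y_s|<1$ for some $0\leq s<L$. It follows that $|X_L|\leq|Y_s|<3(2k)^{L-1}\leq(2k)^L$.
\end{proof}

Assume now that the chain of length $0$ is bad. We define families $\mathcal{T}_0,\dots,\mathcal{T}_L$, where $\mathcal{T}_t$ consists of bad chains of length $t$. Let $\mathcal{T}_0$ contain the chain of length $0$. For $t<L$ and for each chain in $\mathcal{T}_t$, fix one set $Y$ as in Claim \ref{claim:split}, and put all extensions of this chain through $Y$ into $\mathcal{T}_{t+1}$. By induction on $t$, the last sets $X_t$ of the chains in $\mathcal{T}_t$ are pairwise disjoint and have total size at least $3^{-kt}|V|$. Let $W$ be the union of the last sets of the chains in $\mathcal{T}_L$. By Claim \ref{claim:small},
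\begin{equation}\label{eq:mass}
3^{-kL}|V|\leq|W|<(2k)^L|\mathcal{T}_L|.
\end{equation}

\begin{claim}\label{claim:count}
$|\mathcal{T}_L|\leq(Ck\log k)^{dL}$.
\end{claim}

\begin{proof}
For $x\in W$, let $X_0(x)\supseteq Y_0(x)\supseteq\dots\supseteq X_L(x)$ be the unique chain in $\mathcal{T}_L$ whose last set contains $x$. Put
$$
I=\{(s,u,\ell): 0\leq s<u\leq L,\ 1\leq\ell\leq m_{u-s}\}.
$$
For $i=(s,u,\ell)\in I$, set $a(i)=s$ and $b(i)=u$, and let $y_i(x)$ be the $\ell$-th entry of the list $S(Y_s(x),u-s)$. Define $f$ as in Lemma \ref{lem:delay}.

We show by induction on $u$ that if $x,x'\in W$ satisfy $f_j(x)=f_j(x')$ for all $j$ with $b(j)\leq u$, then their chains coincide up to and including $X_u$, and also $Y_u(x)=Y_u(x')$ if $u<L$. The last assertion follows from the first, because a single set $Y$ was fixed for each chain in $\mathcal{T}_u$. The first assertion is trivial for $u=0$. For $u\geq 1$, the induction hypothesis shows that the two chains coincide up to and including $Y_{u-1}$. The coordinates $j$ with $b(j)=u$ then show that $N(x)$ and $N(x')$ agree on $S(Y_s,u-s)$ for all $s<u$. So $x$ and $x'$ lie in the same class of $Y_{u-1}$, that is, $X_u(x)=X_u(x')$.

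In particular, $Y_s(x)$ is determined by the values $f_j(x)$ with $b(j)\leq s$, so the hypothesis of Lemma \ref{lem:delay} holds. The case $u=L$ shows that $|\mathcal{T}_L|\leq|f(W)|$. Take $\lambda=1/(4k\log k)$. Then
$$
\sum_{j\geq 1}m_j\lambda^j\leq 12C_0d\sum_{j\geq 1}j\,2^{-j}(\log k)^{1-j}\leq 24C_0d.
$$
For each $j\geq 1$, at most $Lm_j$ elements $i\in I$ have $b(i)-a(i)=j$. Hence Lemma \ref{lem:delay} gives
$$
|\mathcal{T}_L|\leq\lambda^{-dL}\exp\Big(L\sum_{j\geq 1}m_j\lambda^j\Big)\leq\left(4e^{24C_0}k\log k\right)^{dL}. \qedhere
$$
\end{proof}

Since $2k\leq 3^k$, combining \eqref{eq:mass} with Claim \ref{claim:count} gives $|V|<(9^k(Ck\log k)^d)^L$, contrary to the hypothesis. So the chain of length $0$ is good, and its witness is a decomposable set of size $k^L$.
\end{proof}

\section{Proof of Theorem \ref{thm:EH}}\label{sect:EH}

It remains to choose the parameters in Lemma \ref{lem:main}. For small values of $n$ we use the usual greedy argument from Ramsey theory.

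\begin{lemma}\label{lem:greedy}
In a graph or a tournament, every set of at least $2^s$ vertices contains a decomposable set of size $s+1$.
\end{lemma}

\begin{proof}
This is clear for $s=0$. For $s\geq 1$, pick a vertex $x$ in the set. Among the other vertices of the set, at least $2^{s-1}$ lie in $N(x)$, or at least $2^{s-1}$ lie outside $N(x)$. By induction, these contain a decomposable set of size $s$, and adding $x$ keeps it decomposable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EH}]
Let $G$ be an $n$-vertex graph or tournament of VC-dimension at most $d$. In both cases, it suffices to find a decomposable set of the stated size. Let $C$ be the constant from Lemma \ref{lem:main}. Choose an integer $k\geq 2$ with $Ck\log k\leq k^{1+\gamma/4}$, and then choose $d_0$ such that
$$
9^k\leq k^{\gamma d_0/4}\qquad\text{and}\qquad d_0\geq k^{2/\gamma}.
$$
Let $d\geq d_0$ and put $z=n^{(1-\gamma)/d}$. We distinguish three ranges for $z$.

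If $z\leq 2$, then any set of $\min\{n,2\}$ vertices is decomposable and large enough. If $2<z\leq k^{2/\gamma}$, then $n>2^d$, and Lemma \ref{lem:greedy} gives a decomposable set of size $d+1\geq z$. Finally, suppose that $z>k^{2/\gamma}$, and let $L=\lceil\log_kz\rceil$. Then $L\leq(1+\gamma/2)\log_kz$, and so
$$
\left(9^k(Ck\log k)^d\right)^L\leq k^{(1+\gamma/2)dL}\leq z^{(1+\gamma/2)^2d}=n^{(1+\gamma/2)^2(1-\gamma)}\leq n.
$$
By Lemma \ref{lem:main}, there is a decomposable set of size $k^L\geq z$.

For the last assertion of the theorem, let $d\geq 1$ be arbitrary and take $k=2$. Put $c=1/(2\log(162C))$, so that $9^2(2C)^d\leq 2^{d/(2c)}$, and let $z=n^{c/d}$. As before, we may assume that $z>2$. Then $L=\lceil\log z\rceil\leq 2\log z$, whence $(9^2(2C)^d)^L\leq z^{d/c}=n$. Lemma \ref{lem:main} gives a decomposable set of size $2^L\geq z$.
\end{proof}

\section{Proof of Theorem \ref{thm:Rodl}}\label{sect:Rodl}

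The following bound on the number of independent sets in a locally dense graph is proved by the method of Kleitman and Winston \cite{KW}. In this form it appears in the survey of Samotij \cite{Samotij}.

\begin{lemma}[\cite{KW,Samotij}]\label{lem:KW}
Let $G$ be an $n$-vertex graph, let $0\leq\varepsilon\leq 1$, and let $\ell,R$ be positive integers with $R\geq e^{-\varepsilon\ell}n$. Suppose that every set $U$ of at least $R$ vertices spans at least $\varepsilon\binom{|U|}{2}$ edges. Then for every integer $s\geq\ell$, the number of independent sets of size $s$ in $G$ is at most $\binom{n}{\ell}\binom{R}{s-\ell}$.
\end{lemma}

If the conclusion of Theorem \ref{thm:Rodl} fails, then this lemma applies both to $G$ and to its complement. Homogeneous sets are then so rare that a random sample contains no large one, contradicting the definition of $\eta_d$. As mentioned above, this way of passing from homogeneous sets to nearly homogeneous sets is from \cite{BFP}.

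\begin{proof}[Proof of Theorem \ref{thm:Rodl}]
By Theorem \ref{thm:EH}, we have $\eta_d\geq c/(2d)>0$. Set
$$
K:=\lfloor\varepsilon^{-\beta}\rfloor,\qquad
\ell:=\lceil\varepsilon^{-1}\ln K\rceil,\qquad
s:=\lceil K^{\eta_d}\rceil,\qquad
R:=\lceil n/K\rceil .
$$
Since $\beta\eta_d>1$, we have $\ell\ln K=o(s)$ as $\varepsilon\to 0$. If $n\leq K$, then a single vertex can serve as $U$. So assume that $n>K$. Then $\varepsilon^{\beta}n\leq R\leq 2n/K$ and $R\geq e^{-\varepsilon\ell}n$.

Suppose that no set $U$ as in the theorem exists. By Lemma \ref{lem:KW}, applied to $G$ and to its complement, $G$ has at most $2\binom{n}{\ell}\binom{R}{s-\ell}$ homogeneous sets of size $s$. Choose a set $T$ of $K$ vertices uniformly at random. It contains any given set of size $s$ with probability at most $(K/n)^s$. So the expected number of homogeneous sets of size $s$ in $T$ is at most
$$
2n^{\ell}\cdot\frac{(2n/K)^{s-\ell}}{(s-\ell)!}\cdot\left(\frac Kn\right)^s=\frac{2K^{\ell}\,2^{s-\ell}}{(s-\ell)!}.
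$$
The numerator is $2^{O(s)}$ and the denominator is $s^{\Omega(s)}$, so this is less than $1$ when $\varepsilon$ is small enough. Hence, for some choice of $T$, the graph $G[T]$ has no homogeneous set of size $s$. But $G[T]$ has $K$ vertices and VC-dimension at most $d$, so it has a homogeneous set of size at least $K^{\eta_d}$, and therefore one of size $s$. This contradiction completes the proof.
\end{proof}

\section{Concluding remarks}

We have determined $\eta_d$ asymptotically, but not its exact value for any fixed $d$. Taking $k=d$ in Lemma \ref{lem:main} shows that, for large $d$, all sufficiently large $n$-vertex graphs of VC-dimension at most $d$ have homogeneous sets of size $n^{(1-\gamma)/(2d)}$ with $\gamma=O(\log\log d/\log d)$. On the other hand, Claim \ref{claim:sharp} gives $1/\eta_d\geq 2d-6$. Is it true that $1/\eta_d=2d+O(1)$? Claim \ref{claim:sharp} concerns graphs only, so it is also natural to ask whether the exponent $(1-o(1))/d$ is optimal for tournaments.

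\end{document}
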